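\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gH}{\mathfrak H}
\newcommand{\ttS}{\mathtt S}
\newcommand{\ttT}{\mathtt T}
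\newcommand{\pure}{\mathrm{pure}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Exotic Tate cycles on Hilbert modular varieties mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a Hilbert modular form of parallel weight $2$ with complex multiplication. Over a real quadratic field, we prove the Tate conjecture for the $\pi$-isotypic part of the Hilbert modular surface modulo every odd unramified prime, with no condition on the Satake parameters. It follows that every Hilbert modular surface satisfies the Tate conjecture modulo a set of primes of density one. In every even degree, at primes inert in the CM field, we construct cycle classes outside the span of the Goren--Oort cycles. The new cycles come from line bundles on unitary Shimura varieties of large dimension.
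\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a finite field, the Tate conjecture is open already for divisors on surfaces. Reductions of Hilbert modular varieties are a good place to test it, because their Frobenius eigenvalues are known. This paper is about the primes at which these eigenvalues force more Tate classes than the supersingular locus can supply.

Let $F$ be a totally real field of even degree $g$, let $p>2$ be unramified in $F$, and put $k=\overline\FF_p$. Let $X$ be the Hilbert modular scheme of a neat level $K=K^pK_p$ with $K_p=\GL_2(\cO_F\otimes\Z_p)$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_F)$ of parallel weight $2$, with central character of finite order and with nonzero $K$-fixed vectors. For $\ell\ne p$, write $H^g(X_k)[\pi]$ for the multiplicity space of $\pi$ in $H^g(X_k,\Ql)$ under the prime-to-$p$ Hecke algebra. By \cite{BL}, it has dimension $2^g$, and up to semisimplification it is the tensor induction of the Galois representation $\rho_\pi$. We consider the subspaces
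\[
\cA_p(\pi)\subseteq \cT_p(\pi)\subseteq H^g(X_k)(g/2)[\pi].
\]
Here $\cA_p(\pi)$ is cut out by the classes of algebraic cycles on $X_k$, and $\cT_p(\pi)$ is the sum of the generalized eigenspaces of Frobenius whose eigenvalues are roots of unity. Neither depends on $K^p$. The equality $\cA_p(\pi)=\cT_p(\pi)$ implies the Tate conjecture for the $\pi$-isotypic part over all finite extensions of $\FF_p$.

Suppose that $p$ is inert in $F$, and let $\alpha,\beta$ be the eigenvalues of $\rho_\pi(\Frob_{p^g})$. Tian and Xiao \cite[Theorem~1.1]{TX} proved that their Goren--Oort cycles span a subspace of $\cA_p(\pi)$ of dimension $\binom g{g/2}$ if $\alpha\neq\beta$. They deduced that $\cA_p(\pi)=\cT_p(\pi)$ \emph{if $\alpha/\beta$ is not a root of unity}. If $\alpha/\beta$ is a root of unity, then $\dim\cT_p(\pi)=2^g$ and other cycles are needed. In \cite[Remark~1.2(2)]{TX} they ask for such ``exotic'' cycles when $\alpha=\beta$.

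The excluded case is far from rare when $\pi$ has complex multiplication (CM), that is, when $\pi$ is induced from a Hecke character of a CM extension $E/F$. Indeed $\alpha=-\beta$ whenever $p$ is inert in $E$. For example, the curve $y^2=x^5+1$ gives a form over $\Q(\sqrt5)$ with CM by $\Q(\zeta_5)$, and for this form the hypothesis of \cite{TX} fails at \emph{every} inert prime. We prove the following two theorems.

\begin{theorem}\label{T:surfaces}
Assume that $g=2$.
\begin{enumerate}
\item If $\pi$ has CM, then $\cA_p(\pi)=\cT_p(\pi)$ for every odd prime $p$ that is unramified in $F$ and at which $\pi$ is spherical. In particular, for inert $p$ there is no condition on $\alpha/\beta$.
\item Let $\widetilde X$ be a smooth projective toroidal compactification of a Hilbert modular surface of arbitrary neat level. For all $p$ in a set of primes of density one, $\widetilde X$ satisfies the Tate conjecture over every finite field of characteristic $p$.
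\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:higher}
Let $g$ be any positive even integer. Assume that $\pi$ has CM by $E$ and that $p$ is inert in $E$. Then
\[
\dim\cA_p(\pi)\ \geq\ \binom g{g/2}+2\binom g{g/2-1}.
\]
\end{theorem}

For $g=2,4,6$ this gives $4,14,50$ of the $4,16,64$ Tate classes, where the Goren--Oort cycles give $2,6,20$.

\begin{remark}
\begin{enumerate}
\item The theorem of Tian and Xiao has been extended to many other Shimura varieties by Helm--Tian--Xiao \cite{HTX} and Xiao--Zhu \cite{XZ}, and to ramified primes by van den Hove \cite{vdH}. These results use cycles in the basic locus and require a general Satake parameter. The extra classes in Theorem~\ref{T:higher} cannot be supported on the supersingular locus, since that locus is the union of the Goren--Oort cycles \cite{LT}.

\item In characteristic zero, the Tate conjecture for Hilbert modular surfaces is due to Harder--Langlands--Rapoport \cite{HLR}, Murty--Ramakrishnan \cite{MR} and Klingenberg \cite{Kli}. We use their results. Reductions of Hirzebruch--Zagier cycles were studied by Langer \cite{La1,La2}. The treatment of non-CM forms in Theorem~\ref{T:surfaces}(2) combines these works with \cite{TX}, and we claim no novelty for it. The new ingredient is part (1).

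\item The preprint \cite{OAI} gives the Tate conjecture for abelian varieties over finite fields. It does not apply here: to our knowledge, no algebraic correspondence is known between the $\pi$-part of $X$ and an abelian variety for a general CM form $\pi$. We use none of its results.

\item We do not prove the full conjecture. For $g=2$, what remains at odd primes of good reduction is the case of non-CM forms at a set of primes of density zero. For $g\geq4$, the bound in Theorem~\ref{T:higher} is smaller than $2^g$. Our method rests on the Grothendieck--Lefschetz theorem for line bundles, whose analogue in higher codimension is not known.
\end{enumerate}
\end{remark}

\subsection{Overview of the proof}
We map a component of a Hilbert or quaternionic Shimura surface to a unitary Shimura variety $Y$ of signature $(6,1)$ at two real places. The classes attached to a CM form are theta lifts from $\U(1)$, and they extend to classes in $H^2(Y)$.

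The gain is that $Y$ is large. By means of Hasse invariants, the union $Z$ of its Ekedahl--Oort strata of dimension at most $3$ is a set-theoretic complete intersection. Hence line bundles extend from $Z$ to $Y$, up to powers of $p$. Under a simple condition on $p$, the variety $Z$ is covered by Deligne--Lusztig threefolds, on which the classes in question are divisor classes. We conclude that all of $H^2(Y_k)$ is algebraic (Theorem~\ref{T:unitary}), and we restrict to the surface. The intersection matrix of \cite{TX} then carries the new classes from surfaces to all even dimensions.

Several ingredients have a history. Reduction to small strata by Hasse invariants goes back to Oort \cite{Oort}, and we use the invariants of Goldring--Koskivirta \cite{GK} and Boxer \cite{Box}. The theta classes are those of Kazhdan \cite{Kaz} and Anderson \cite{And}; see also \cite{BMM}. Ichino and Prasanna \cite{IP} obtain Hodge classes on quaternionic Shimura varieties by restricting theta classes from a larger Shimura variety. The use of theta one-forms on ball quotients to produce cycles in \cite{OAI} also suggested looking at them here.

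\subsection*{Structure of the paper}
Section~\ref{S:EO} describes the small Ekedahl--Oort strata of $Y$, and Section~\ref{S:div} proves that $H^2(Y_k)$ is algebraic. Section~\ref{S:Tate} states the key result on quaternionic surfaces (Theorem~\ref{T:key}) and deduces the main theorems from it. Theorem~\ref{T:key} is proved in Section~\ref{S:theta}. The appendix treats Deligne--Lusztig varieties of dimension at most three.

\subsection{Notation}
We fix isomorphisms $\iota_p:\C\cong\overline\Q_p$ and $\C\cong\Ql$. We write $H^i(-)$ for cohomology with coefficients in $\Ql$, and we omit Tate twists when Frobenius plays no role. A class is \emph{algebraic} if it is a $\Ql$-linear combination of cycle classes. Frobenius elements are geometric. A variety over $k$ is defined over a finite field, so its cohomology has weights. If $T$ is smooth, then $H^i(T)$ has weights $\geq i$, and $H^i_\pure(T)$ denotes the subspace of weight $i$.

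Let $E/F$ be a CM extension unramified above $p$. For a prime $\gq\mid p$ of $E$, let $\Sigma_\gq$ be the set of embeddings $E\to\C$ that induce $\gq$ through $\iota_p$, and put $f_\gq=\#\Sigma_\gq$. A set $\Psi$ of embeddings of $E$ is \emph{balanced} if
\[
\#(\Psi\cap\Sigma_\gq)=\#(\Psi\cap\Sigma_{\bar\gq})\qquad\text{for all }\gq\mid p .
\]
If no prime of $F$ above $p$ splits in $E$, then every $\Psi$ is balanced. References to \cite{TX} follow the numbering of the arXiv version.

\section{Ekedahl--Oort stratification}\label{S:EO}

\subsection{Unitary Shimura varieties}\label{S:unitary}
Let $E/F$ be a CM extension unramified above $p$. Let $V$ be a hermitian space over $E$ of dimension $n\geq7$ containing a self-dual $\cO_{E,(p)}$-lattice $\Lambda$. Assume that $V$ has signature $(n-1,1)$ at a nonempty set $D$ of real places and is positive definite at the others. Choose an embedding $\psi_\tau:E\to\C$ above each real place $\tau$, and put $\Psi=\{\psi_\tau:\tau\in D\}$.

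Let $G$ be the group of similitudes of $V$ with rational multiplier. Choose orthogonal decompositions $V_\tau=V_\tau^+\oplus V_\tau^-$ into positive and negative parts. Let $h(z)$ act on $V_\tau^+$ by $\psi_\tau^{-1}(z)$ and on $V^-_\tau$ by $\psi_\tau^{-1}(\bar z)$. This defines a PEL datum which is unramified at $p$. The tangent space at $h$ of its symmetric domain $\cD_V$ is $\bigoplus_{\tau\in D}\Hom(V_\tau^-,V_\tau^+)$, with the complex structure given by the $\psi_\tau$.

Let $K_V=K_V^pK_{V,p}$ be a neat level, where $K_{V,p}$ is the stabilizer of $\Lambda$. Let $\mathcal Y$ be the corresponding smooth moduli scheme over $\Z_p^\ur$ \cite{Kot}. Its special fiber $Y$ is a $k$-variety of dimension $d=(n-1)\#D$. Let $r_\psi$ be the rank of the $\psi$-part of the Lie algebra of the universal abelian scheme. Then $r_\psi=n-1$ for $\psi\in\Psi$, $r_\psi=1$ for $\bar\psi\in\Psi$, and $r_\psi\in\{0,n\}$ otherwise.

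By \cite{Lan}, $\mathcal Y$ has a smooth toroidal compactification with normal crossings boundary. Hence specialization identifies $H^i(Y)$ with $H^i(\mathcal Y(\C))$. Let $Y^*$ be the normalization of the special fiber of the minimal compactification. It is projective, and the Hodge line bundle $\omega$ extends to an ample line bundle on it. The set $Y^*-Y$ is finite, because the boundary components are attached to a totally definite hermitian space.

\begin{theorem}\label{T:unitary}
If $\Psi$ is balanced, then $c_1:\Pic(Y)\otimes\Ql\to H^2(Y)(1)$ is surjective.
\end{theorem}

The proof occupies this section and the next.

\subsection{The strata}\label{S:strata}
Let $\breve\Z_p$ be the ring of Witt vectors of $k$, with Frobenius $\sigma$ and fraction field $\breve\Q_p$. Put $\breve K=G(\breve\Z_p)$, and fix a $\sigma$-stable Iwahori subgroup $I\subset\breve K$. The Dieudonn\'e module of a point $x\in Y(k)$ determines an element $b_x\in\breve K\mu(p)\breve K$ up to $\sigma$-conjugation by $\breve K$, where $\mu$ is the Hodge cocharacter. The Ekedahl--Oort strata $Y_w$ are indexed by certain elements $w$ of the Iwahori--Weyl group lying in this double coset. We use the following facts.
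\begin{enumerate}
\item A point $x$ lies in $Y_w$ if and only if $b_x$ can be chosen in $IwI$. The stratum $Y_w$ is smooth of pure dimension $\ell(w)$, and $\overline Y_w-Y_w$ is a union of strata of smaller dimension. See \cite{VW}, \cite[\S6]{HR} and \cite[\S3.4]{SYZ}.
\item There is a single stratum of dimension $d$. It is dense and equals the $\mu$-ordinary locus \cite{Moo}.
\item For each $w$, some positive power of $\omega$ has a section $h_w$ on $\overline Y_w$ whose nonvanishing locus is $Y_w$ \cite[Corollary~I.2.3]{GK}.
\end{enumerate}
Let $Y_{\leq i}$ be the reduced union of the strata of dimension at most $i$. It is closed in $Y$.

\begin{lemma}\label{L:proper}
The scheme $Y_{\leq d-1}$ is proper.
\end{lemma}

\begin{proof}
By the valuative criterion and \S\ref{S:strata}(2), it suffices to show that a point $A\in Y(k((t)))$ whose semistable reduction is not good is $\mu$-ordinary. Consider the Raynaud extension $0\to T\to\widetilde A\to A'\to0$ over $k[[t]]$. The rational character group of $T$ is an $E$-vector space of some dimension $e\geq1$. Thus $\Lie T$ is free of rank $e$ over $\cO_E\otimes k[[t]]$, and so $e\leq r_\psi$ for all $\psi$. This forces $e=1$ and $r_\psi\in\{1,n-1\}$ for all $\psi$. The $\psi$-parts of $\Lie A'$ therefore have rank $0$ or $n-2$. By Mazur's inequality, $A'[\gq^\infty]$ is isoclinic of slope $s=\#\{\psi\in\Sigma_\gq:r_\psi=n-1\}/f_\gq$.

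The group $A[\gq^\infty]$ has a filtration with graded pieces $T[\gq^\infty]$, $A'[\gq^\infty]$ and an \'etale group. So its slopes are $(1,s,\dots,s,0)$, each counted $f_\gq$ times. This is the average of the vectors $(1^{r_\psi},0^{n-r_\psi})$ over $\psi\in\Sigma_\gq$, which is the $\mu$-ordinary polygon.
\end{proof}

\begin{prop}\label{P:ci}
There are sections $s_1,\dots,s_{d-3}$ of positive powers of $\omega$ on $Y^*$ with the following property. For $1\leq j\leq d-3$, the zero scheme $Z_j$ of $s_1,\dots,s_j$ is contained in $Y$ and has underlying set $Y_{\leq d-j}$. In particular, $Z_j$ is a local complete intersection of pure dimension $d-j$.
\end{prop}

\begin{proof}
The Hasse invariant of the open stratum extends to a section $s_1$ on $Y^*$, by normality. Its zero locus $Z_1$ has pure dimension $d-1$. Since $Z_1\cap Y$ is proper by Lemma~\ref{L:proper}, any point of $Z_1$ in the finite set $Y^*-Y$ would be isolated in $Z_1$. So $Z_1\subset Y$.

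Let $j\geq2$ and $i=d-j+1$. Let $Y_w$ be a stratum of dimension $i$, and let $R=Y_{\leq i}-Y_w$, which is closed. A power of $h_w$ vanishes on the scheme $\overline Y_w\cap R$, so it extends by zero to $Y_{\leq i}$. The sum over $w$ of suitable such powers is a section on $Y_{\leq i}$ with zero set $Y_{\leq i-1}$. As $Y_{\leq i}$ is closed in $Y^*$, Serre vanishing shows that a power of this section extends to $Y^*$. Take this extension as $s_j$. The last assertion holds because $Z_j$ is cut out by $j$ equations in the smooth variety $Y$ and has dimension at most $d-j$.
\end{proof}

The next argument is the standard description of basic strata, as in \cite[\S2.2]{GH}.

\begin{prop}\label{P:DL}
Assume that $\Psi$ is balanced, and let $\ell(w)\leq3$. Then $Y_w$ is covered by the images of finitely many morphisms $X(u)^{\mathrm{perf}}\to Y_w$. Here $X(u)$ is a Deligne--Lusztig variety of dimension $\ell(w)$ for a reductive group over $\FF_p$ all of whose simple factors are of type $A$.
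\end{prop}

\begin{proof}
Write $w=ub$, where $u$ lies in the affine Weyl group and $b$ has length zero. Choose a representative of $b$ in $G(\breve\Q_p)$, and put $\sigma_b=\mathrm{Ad}(b)\circ\sigma$. This is the Frobenius of an inner form $J$ of $G_{\Q_p}$, and it preserves $I$.

The affine Dynkin diagram of $G$ over $\breve\Q_p$ is a disjoint union of $n$-gons, one for each embedding of $F$. Let $\gp\mid p$ be a prime of $F$ of degree $f$. Then $\sigma_b$ permutes cyclically the $f$ polygons belonging to $\gp$. If $\gp$ is inert in $E$, then $\sigma_b^f$ acts on each of them by a reflection. If $\gp=\gq\bar\gq$, then it acts by the rotation through
\[
\pm\sum_{\psi\in\Sigma_\gq}r_\psi\ \equiv\ \pm\big(\#(\Psi\cap\Sigma_{\bar\gq})-\#(\Psi\cap\Sigma_\gq)\big)=0\pmod n .
\]
In both cases, each $\sigma_b$-orbit of vertices meets each polygon in at most two vertices.

The support of $u$ meets at most three orbits. As $n\geq7$, their union omits a vertex of every polygon. It therefore defines a $\sigma_b$-stable parahoric subgroup $\mathcal P\supset IuI$, whose reductive quotient has simple factors of type $A$. Put
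\[
X(u)=\{yI\in\mathcal P/I: y^{-1}\sigma_b(y)\in IuI\}.
\]
This is a Deligne--Lusztig variety of dimension $\ell(u)=\ell(w)$ for that quotient.

By Lang's theorem for $\mathcal P$, every element of $IwI\subset\mathcal Pb$ is $\sigma$-conjugate to $b$. Hence $Y_w$ lies in the basic locus. By \cite[Theorem~6.30]{RZ}, the basic locus is a finite union of quotients
\[
G'(\Q)\backslash \mathcal M\times G(\A^{\infty,p})/K_V^p ,
\]
where $G'$ is an inner form of $G$ with $G'(\Q_p)=J(\Q_p)$ and $G'(\A^{\infty,p})=G(\A^{\infty,p})$. By \cite[Proposition~3.11]{Zhu}, the perfection of the reduced Rapoport--Zink space $\mathcal M$ is the variety of cosets $y\breve K$ with $y^{-1}b\sigma(y)\in\breve K\mu(p)\breve K$.

Such a coset maps to $Y_w$ exactly when it has a representative $y$ with $y^{-1}\sigma_b(y)\in IuI$. Lang's theorem then gives $y\in J(\Q_p)\mathcal P$. So the preimage of $Y_w$ in $\mathcal M$ is the union of the $J(\Q_p)$-translates of the image of $X(u)$. Finitely many translates suffice to cover $Y_w$, because
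$G'(\Q)\backslash G'(\A^\infty)/(J(\Q_p)\cap\mathcal P)K_V^p$ is finite.
\end{proof}

\section{Divisors on unitary Shimura varieties}\label{S:div}

We keep the notation of Section~\ref{S:EO}, and put $Z_0=Y^*$ and $Z=Z_{d-3}$.

\begin{lemma}\label{L:lef}
The restriction map $H^2(Y)\to H^2(Z)$ is injective, and the restriction map $\Pic(Y)[1/p]\to\Pic(Z)[1/p]$ is surjective.
\end{lemma}

\begin{proof}
Fix $1\leq j\leq d-3$, and put $P=Z_{j-1}$ and $Q=Z_j$. Then $Q$ is an ample Cartier divisor in $P$, and $e=\dim P\geq4$. The scheme $P\cap Y$ is a local complete intersection containing $Q$. It is enough to prove both assertions for the restriction from $P\cap Y$ to $Q$.

Let $\mathcal K$ be the derived direct image of $\Ql$ under $P\cap Y\to P$. The sheaf $\Ql[e]$ is perverse on $P\cap Y$, so $\mathcal K[e]$ lies in perverse degrees $\geq0$. As $P-Q$ is affine, Artin vanishing \cite[\S4.1]{BBD} gives $H^2_c(P-Q,\mathcal K)=0$. Hence $H^2(P\cap Y)=H^2(P,\mathcal K)\to H^2(Q)$ is injective.

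Now let $M$ be a line bundle on $Q$, and let $Q_m$ be the zero scheme of $s_j^m$ in $P$. The $a$-th power of the absolute Frobenius of $Q_{p^a}$ factors through $Q$. So $M^{p^a}$ extends to $Q_{p^a}$. The obstruction to extending a line bundle from $Q_m$ to $Q_{m+1}$ lies in $H^2(Q,\cO_P(-mQ)|_Q)$. This group vanishes for $m\gg0$, since $Q$ is Cohen--Macaulay of pure dimension at least $3$. For $a\gg0$, the bundle $M^{p^a}$ therefore extends to the formal completion of $P$ along $Q$.

The scheme $P$ has depth $\geq2$ at all closed points, and depth $\geq3$ at those of $Q$. By the effective Lefschetz theorem \cite[XII, Corollaire~3.4]{SGA2}, the formal bundle comes from a line bundle on an open neighborhood of $Q$ in $P$. The complement of this neighborhood is finite, because $Q$ is ample. Complete intersection local rings of dimension $\geq4$ are parafactorial \cite[XI, Th\'eor\`eme~3.13]{SGA2}. So the bundle extends to $P\cap Y$.
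\end{proof}

\begin{lemma}\label{L:descent}
Let $a:Z'\to Z$ be a surjective morphism with $Z'$ smooth and projective. Let $c\in H^2(Z)$ be a class such that $a^*c$ is algebraic. Then there is $\lambda\in\Pic(Z)\otimes\Ql$ with $a^*c_1(\lambda)=a^*c$.
\end{lemma}

\begin{proof}
Put $R=Z'\times_ZZ'$, with projections $p_1,p_2$. By de Jong's theorem there is a surjection $R'\to R$ with $R'$ smooth and projective. Let $N$ be the kernel of $p_1^*-p_2^*:\NS(Z')_\Q\to\NS(R')_\Q$. The two pullbacks of $a^*c$ to $R'$ agree, and $\NS(R')\otimes\Ql$ injects into $H^2(R')$. Hence $a^*c\in N\otimes\Ql$. It suffices to show that a line bundle $M$ on $Z'$ with class in $N$ has a positive power that descends to $Z$.

The bundle $p_1^*M\otimes p_2^*M^{-1}$ on $R$ is numerically trivial. It is therefore torsion, because $k=\overline\FF_p$ \cite[Lemma~2.16]{Keel}. After replacing $M$ by a power, we obtain an isomorphism $p_1^*M\cong p_2^*M$. Its failure to satisfy the cocycle condition is a unit on the proper $k$-scheme $Z'\times_ZZ'\times_ZZ'$, and such a unit has finite order. So a further power of $M$ carries a descent datum. On perfections, descent along proper surjections is effective for line bundles \cite[Theorem~4.1]{BS}. Since $\Pic(Z^{\mathrm{perf}})=\Pic(Z)[1/p]$, the lemma follows.
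\end{proof}

\subsection{Proof of Theorem~\ref{T:unitary}}
The weights of $H^2(Y)$ are $\geq2$, and those of $H^2(Z)$ are $\leq2$. By Lemma~\ref{L:lef}, $H^2(Y)$ is therefore pure of weight $2$. Let $a:Z'\to Z$ be the disjoint union of smooth projective alterations of the irreducible components of $Z$. Extending $a$ to a smooth proper hypercovering shows that the kernel of $a^*$ on $H^2(Z)$ has weights $<2$. Hence
\begin{equation}\label{E:inj}
H^2(Y)\longrightarrow H^2(Z')\quad\text{is injective.}
\end{equation}

Let $c\in H^2(Y)$, and let $C$ be an irreducible component of $Z$. By Propositions~\ref{P:ci} and~\ref{P:DL}, there is a dominant map $T^{\mathrm{perf}}\to C$, where $T$ is a component of a three-dimensional Deligne--Lusztig variety of type $A$. The pullback of $c$ lies in $H^2_\pure(T)$. By Proposition~\ref{P:app}, it vanishes on a dense open subset of $T$. Over a dense open subset of $C$, the map is finite \'etale after perfection. Taking the trace, we see that $c$ vanishes on a dense open subset of $C$.

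Thus the pullback of $c$ to $Z'$ vanishes on a dense open subset. By the Gysin sequence, it is a combination of divisor classes. Lemmas~\ref{L:descent} and~\ref{L:lef} now give $\lambda\in\Pic(Y)\otimes\Ql$ such that $c-c_1(\lambda)$ vanishes on $Z'$. By \eqref{E:inj}, $c=c_1(\lambda)$. \qed

\section{Tate classes on Hilbert modular varieties}\label{S:Tate}

\subsection{Quaternionic Shimura surfaces}\label{S:quat}
Let $B$ be a quaternion algebra over $F$ that is split at all finite places and at exactly two real places $\tau_1,\tau_2$. Let $\mathcal S$ be the integral canonical model over $\Z_p^\ur$ of the Shimura surface of level $K$ attached to $B^\times$. Any of the Deligne homomorphisms of \cite[\S2.1]{TX} may be used, since they give the same connected components. If $g=2$, then $\mathcal S$ is the Hilbert modular surface, and otherwise it is projective. In both cases, specialization identifies $H^2(\mathcal S_k)$ with the cohomology of
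\[
\mathcal S(\C)=B^\times_+\backslash\gH^2\times\GL_2(\A_F^\infty)/K ,
\]
where $\gH$ is the upper half plane. The space $H^2(\mathcal S_k)[\pi]$ is the direct sum of four lines. They are represented by harmonic forms which have type $(1,0)$ or $(0,1)$ in each of the two variables.

Suppose now that $\pi$ is induced from a unitary Hecke character $\chi$ of a CM extension $E$. Since $\pi$ is spherical at $p$, both $E/F$ and $\chi$ are unramified above $p$. Since $\pi$ has weight $2$, there is a CM type $\Phi=\{\phi_\tau\}$ with $\chi_\tau(z)=\phi_\tau(z)/|\phi_\tau(z)|$ for every real place $\tau$.

Let $\Psi=\{\psi_{\tau_1},\psi_{\tau_2}\}$ be a pair of embeddings of $E$ above $\tau_1$ and $\tau_2$. We denote by $H^\Psi\subset H^2(\mathcal S_k)[\pi]$ the line whose type in the $i$-th variable is $(1,0)$ if $\psi_{\tau_i}=\phi_{\tau_i}$, and $(0,1)$ otherwise. As $\Psi$ varies, we obtain each of the four lines once.

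\begin{theorem}\label{T:key}
If $\Psi$ is balanced, then $H^\Psi$ consists of algebraic classes on $\mathcal S_k$. In particular, if no prime of $F$ above $p$ splits in $E$, then all of $H^2(\mathcal S_k)[\pi]$ is algebraic.
\end{theorem}

This is proved in Section~\ref{S:theta}. We first deduce the main theorems from it.

\subsection{Proof of Theorem~\ref{T:surfaces}(1)}
Here $E$ is a quartic field, and $\Psi$ runs over its four CM types. Write $\rho_\pi=\mathrm{Ind}\,\chi_0$, where $\chi_0$ is an algebraic Hecke character of $E$. Replacing $\chi_0$ by its conjugate if necessary, we have $\chi_0((x))=\prod_{\phi\in\Phi}\phi(x)$ for all $x$ congruent to $1$ modulo the conductor. Let $\gq_\psi$ be the prime induced by an embedding $\psi$. By \cite{BL}, the eigenvalues of $\Frob_p^4$ on $H^2(X_k)[\pi]$ are the four numbers
\[
\lambda_\Psi=\prod_{\psi\in\Psi}\chi_0(\gq_\psi)^{4/f_{\gq_\psi}} .
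\]
So $\dim\cT_p(\pi)$ is the number of $\Psi$ for which $\lambda_\Psi/p^4$ is a root of unity.

We claim that \emph{if $\Psi=\gamma\Phi$ for some $\gamma\in\Gal(\overline\Q/\Q)$ and $\lambda_\Psi/p^4$ is a root of unity, then $\Psi$ is balanced}. Let $v$ be the valuation given by $\iota_p$, with $v(p)=1$, and put $a_\gq=\#(\Psi\cap\Sigma_\gq)$. A power of $\gq$ is principal, so $v(\gamma\chi_0(\gq))=\#(\gamma\Phi\cap\Sigma_\gq)=a_\gq$. The equality $v(\gamma\lambda_\Psi)=4$ therefore reads $\sum_\gq a_\gq^2/f_\gq=1$. Since $\sum a_\gq=2$ and $\sum f_\gq=4$, we get
\[
\sum_{\gq\mid p}\frac{(a_\gq-f_\gq/2)^2}{f_\gq}=1-2+1=0 .
\]
Thus $a_\gq=f_\gq/2=a_{\bar\gq}$ for all $\gq$, which proves the claim.

The Galois orbit of $\Phi$ has either four elements or the two elements $\Phi,\bar\Phi$. In the first case, the claim bounds $\dim\cT_p(\pi)$ by the number of balanced $\Psi$. By Theorem~\ref{T:key}, that number is at most $\dim\cA_p(\pi)$, and we are done.

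In the second case, let $\Psi$ be one of the other two CM types. Then $\#(\gamma\Phi\cap\Psi)=1$ for all $\gamma$. If $\widetilde E$ is the Galois closure of $E$, the character $\prod_{\psi\in\Psi}\chi_0\circ N_{\widetilde E/\psi(E)}$ is therefore the norm times a character of finite order. The Galois representation $H^2(X_{\overline\Q})(1)[\pi]$ is semisimple \cite{Nek}, so it contains a two-dimensional space of Tate classes. By \cite{MR,Kli}, these classes are algebraic in characteristic zero. They have Hodge type $(1,1)$, so they span the two lines $H^\Psi$ with $\Psi\neq\Phi,\bar\Phi$. By specialization, these two lines lie in $\cA_p(\pi)$.

Let $e$ be the number of balanced types among $\Phi,\bar\Phi$. Theorem~\ref{T:key} gives $\dim\cA_p(\pi)\geq2+e$, and the claim gives $\dim\cT_p(\pi)\leq 2+e$. \qed

\subsection{Proof of Theorem~\ref{T:surfaces}(2)}
The space $H^2(\widetilde X)$ is the orthogonal direct sum of three parts \cite{HLR}: the span of the boundary curves, the span of the Chern classes of the two Hodge line bundles on each component, and the isotypic spaces of finitely many cuspidal $\pi$. The first two parts are algebraic. A cuspidal class that is algebraic on $X_k$ is algebraic on $\widetilde X_k$, since the kernel of restriction is spanned by boundary curves. By part (1), it remains to fix a non-CM form $\pi$ and to prove that $\cA_p(\pi)=\cT_p(\pi)$ outside a set of density zero.

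Let $\rho'_\pi$ be the conjugate of $\rho_\pi$ under $\Gal(F/\Q)$. The projectivization of $\rho_\pi$ induces a homomorphism $\Gal(\overline\Q/\Q)\to\PGL_2^2\rtimes S_2$. Let $\cG$ be the Zariski closure of its image. As $\pi$ is not CM, $\cG\cap\PGL_2^2$ surjects onto both factors. By Goursat's lemma there are two cases, up to conjugation:
\[
\text{(a)}\quad\cG=\PGL_2^2\rtimes S_2,\qquad\qquad\text{(b)}\quad\cG=\PGL_2\times S_2\ \text{ with $\PGL_2$ diagonal.}
\]

For a prime $\gp$ of $F$, let $u_\gp$ be the ratio of the eigenvalues of $\rho_\pi(\Frob_\gp)$. We discard the primes $p$ for which some $u_\gp$ with $\gp\mid p$ is a root of unity. In case (a), we also discard the split primes $p=\gp_1\gp_2$ for which $u_{\gp_1}u_{\gp_2}^{\pm1}$ is a root of unity. All these numbers have degree at most $4$ over the Hecke field of $\pi$, so the roots of unity that occur have bounded order. The discarded Frobenius elements thus lie in a closed conjugation-invariant subset of $\cG$ that contains no connected component. (On the non-identity component, note that the first coordinate of the squaring map is dominant.) By the Chebotarev theorem in the form \cite[Theorem~3]{Raj}, the discarded primes have density zero.

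For the remaining inert primes, apply \cite[Theorem~1.1]{TX}. For split primes, the squares of the Frobenius eigenvalues on $H^2(X_k)(1)[\pi]$ are $u_{\gp_1}^{\pm1}u_{\gp_2}^{\pm1}$ up to roots of unity. So $\cT_p(\pi)=0$ in case (a), and $\dim\cT_p(\pi)=2$ in case (b). In case (b), $\rho'_\pi$ is a twist of $\rho_\pi$ by a character of finite order. There is then a Tate class in characteristic zero, and it is algebraic by \cite{HLR}. Hence $\cA_p(\pi)\neq0$, and we only have to exclude $\dim\cA_p(\pi)=1$.

Suppose that $\cA_p(\pi)$ is a line. The partial Frobenius $\Fr_1$ at $\gp_1$ is a finite endomorphism of $X_k$ of degree $p$ commuting with the prime-to-$p$ Hecke operators. It acts on $\cA_p(\pi)$ by a scalar $a$. By the congruence relation \cite[Appendix]{Nek}, $a$ is an eigenvalue of $\rho_\pi(\Frob_{\gp_1})$ up to a root of unity. So $a^2/p$ is $u_{\gp_1}^{\pm1}$ up to a root of unity.

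The intersection form on $\NS(\widetilde X_k)_\Q$ is nondegenerate, and it pairs $\pi$ with $\pi^\vee=\pi\otimes\omega_\pi^{-1}$, where $\omega_\pi$ is the central character. After shrinking $K^p$, the twist by $\omega_\pi^{-1}$ is realized by multiplication by a locally constant function $f$. So there are algebraic $\pi$-isotypic classes $x,x'$ with $x\cdot fx'\neq0$. Choose $m\geq1$ such that $\Fr_1^m$ preserves every connected component. Pulling back by $\Fr_1^m$ gives $p^m(x\cdot fx')=a^{2m}(x\cdot fx')$. Then $u_{\gp_1}$ is a root of unity, which is a contradiction. \qed

\subsection{Goren--Oort cycles over surfaces}\label{S:GO}
We turn to Theorem~\ref{T:higher}. For $g=2$ it is contained in Theorem~\ref{T:key}, so let $g\geq4$, let $p$ be inert in $F$, and put $r=g/2-1$. We recall what we need from \cite{TX}.

Let $\mathfrak B$ be the set of periodic semi-meanders with $g$ nodes and $r$ arcs; it has $\binom gr$ elements. Each $\ga\in\mathfrak B$ defines a proper subvariety of $X_k$ of codimension $r$. It is an iterated $\mathbb P^1$-bundle over a surface $\Sh_\ga=\Sh(G_{\ttS_\ga,\ttT_\ga})$ of the type considered in \S\ref{S:quat}, where $\#\ttS_\ga=2\#\ttT_\ga=2r$. This gives Gysin and restriction maps
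\[
H_\ga:=H^2(\Sh_{\ga,k})(1)[\pi]\xrightarrow{\ \Gys_\ga\ }H:=H^g(X_k)(g/2)[\pi]\xrightarrow{\ \Res_\ga\ }H_\ga .
\]
The map $\Gys_\ga$ sends algebraic classes to algebraic classes. The Gram product $\langle\ga|\gb\rangle\in\Z[v^{\pm1}]$ has the following properties.
\begin{enumerate}
\item If $\langle\ga|\gb\rangle=0$, then $\Res_\ga\circ\Gys_\gb$ factors through $H^0(\Sh')[\pi]$, where $\Sh'$ is a zero-dimensional Shimura variety $\Sh(G_{\ttS',\ttT'})$ with $\#\ttT'=g/2$ \cite[Theorem~4.3(1)]{TX}.
\item Otherwise $\langle\ga|\gb\rangle=(-2)^{m_0}v^{m_v}$, and
\[
\Res_\ga\circ\Gys_\gb=(-2)^{m_0}p^{(\ell(\ga)+\ell(\gb))/2}\,\eta^\star_{\ga,\gb}.
\]
Here $\ell(\ga)$ is an integer attached to $\ga$, and $\eta^\star_{\ga,\gb}$ is an invertible normalized link morphism. Its link has total displacement $m_v$, its indentation degree is $\ell(\ga)-\ell(\gb)$, and its shift is of the form $\boldsymbol t_\ga\boldsymbol t_\gb^{-1}$ \cite[Theorem~4.3(2)]{TX}.
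\item Link morphisms can be composed and inverted, and they are determined by their link, indentation degree and shift. The links from $\ttS_\ga$ to itself are the powers of the fundamental link $\eta_{\ttS_\ga}$, which has total displacement $g$ \cite[\S\S2.15--2.28]{TX}.
\item The determinant of $(\langle\ga|\gb\rangle)$ is a power of $(v^g-v^{-g})^2$ up to sign \cite[Theorem~3.5(2)]{TX}.
\end{enumerate}

The Hecke operator $S_\gp$ at $\gp=p\cO_F$ acts on $\pi$ by the root of unity $s=\alpha\beta/p^g$. Put $\Theta=s^{-g/2}\Frob_{p^g}$. By \cite[Proposition~A.3]{TX}, $\Theta$ acts trivially on $H^0(\Sh')[\pi]$, and its eigenvalues on $H_\ga$ are $\alpha/\beta,\,1,\,1,\,\beta/\alpha$.

The paper \cite{TX} works with $\Frob_{p^{2g}}$, which does not distinguish $\alpha=-\beta$ from $\alpha=\beta$. We need the following refinement of \cite[Proposition~2.26]{TX}.

\begin{lemma}\label{L:half}
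The maps $\Gys_\ga$ and $\Res_\ga$, the maps in the factorization (1), and the Gysin maps of the Goren--Oort cycles of codimension $g/2$ all commute with $\Theta$. The normalized link morphism for $\eta_{\ttS_\ga}^2$ with indentation degree $0$ and shift $\boldsymbol1$ exists, and it acts on $H_\ga$ as $\Theta$.
\end{lemma}

\begin{proof}
The constructions of \cite{TX} use an auxiliary CM field $E'$, unrelated to $E$. The prime $\gp$ splits in $E'$, because $g$ is even. So $\sigma^g$ fixes every embedding of $E'$. The auxiliary unitary Shimura varieties, their Goren--Oort strata and the fibrations of \cite{TX1} are therefore defined over $\FF_{p^g}$.

We start from $\ttS=\emptyset$. By \cite[Proposition~2.30]{TX}, all data that occur then satisfy $\#\ttS=2\#\ttT$ and $\Delta_{\tilde\ttS}=0$. Thus $\tilde\ttS$ has exactly $\#\ttT$ elements above each of the two primes of $E'$ over $\gp$. By the reciprocity law of \cite[\S2.4]{TX}, $\Frob_{p^g}$ acts trivially on the Shimura set $\Sh(T_{E'})$ of the auxiliary torus. The passage from unitary to quaternionic varieties in \cite[Construction~2.12]{TX} consists in taking a fiber over a point of this set. It therefore respects the $\FF_{p^g}$-structures. This proves the first assertion.

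The link $\eta_{\ttS_\ga}^2$ is $\sigma^g$. By \cite[Example~2.20]{TX}, its link morphism on the unitary side is the $(g/2)$-th iterate of the twisted Frobenius, which has indentation degree $g\Delta_{\tilde\ttS}=0$. This iterate is the $p^g$-Frobenius endomorphism composed with the central element $(\underline p^{\,g/2},1)$, where $\underline p$ is the idele equal to $p$ at $\gp$ and $1$ elsewhere.

Lift it to $\Sh_\ga\times\Sh(T_{E'})$ by the same formula. The Frobenius endomorphism is trivial on the second factor. On the set of components of the first factor it acts by $\underline p^{-(2r+2)}=\underline p^{-g}$ \cite[\S2.1]{TX}. The central element acts on that set by its reduced norm $\underline p^{\,g}$. So the lift preserves the neutral component, and it is the lift with shift $\boldsymbol1$. On $H^2(\Sh_{\ga,k})$ it induces $\Frob_{p^g}S_\gp^{-g/2}$. The total displacement is $2g$, so the normalizing factor is $p^{-g}$. This is the factor contributed to $\Theta$ by the Tate twist in $H_\ga$.
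\end{proof}

\subsection{Proof of Theorem~\ref{T:higher}}
Since $p$ is inert in $E$, we have $\alpha=-\beta$. By Theorem~\ref{T:key}, each $H_\ga$ is algebraic. In particular $\Theta$ is semisimple on $H_\ga$, and its $(-1)$-eigenspace $N_\ga$ has dimension $2$. We show that
\begin{equation}\label{E:gys}
\sum_\ga\Gys_\ga:\ \bigoplus_{\ga\in\mathfrak B}N_\ga\longrightarrow H
\end{equation}
is injective. It suffices to show that the matrix $(\Res_\ga\circ\Gys_\gb)$ is invertible on $\bigoplus N_\ga$. By \S\ref{S:GO}(1) and Lemma~\ref{L:half}, its entries vanish when $\langle\ga|\gb\rangle=0$. After multiplication on both sides by the diagonal matrix $(p^{-\ell(\ga)/2})$, the other entries are $(-2)^{m_0}\eta^\star_{\ga,\gb}$.

Join $\ga$ and $\gb$ by an edge when $\langle\ga|\gb\rangle\neq0$. The matrix is block diagonal, with one block for each connected component of this graph. In a given component, choose a vertex $\ga_0$ and a path from $\ga_0$ to each other vertex. Use the link morphisms along these paths to identify each $N_\ga$ with $N=N_{\ga_0}$. Conjugate the Gram matrix by the diagonal matrix of the corresponding powers of $v$.

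Each edge now determines a closed path. Along it, the indentation degrees add up to $0$ and the shifts multiply to $\boldsymbol 1$. By \S\ref{S:GO}(3), the entry of the Gram matrix becomes $(-2)^{m_0}x^m$, where $x=v^g$ and $m\in\Z$. Our entry becomes $(-2)^{m_0}L_m$, where $L_m$ is the normalized link morphism for $\eta_{\ttS_{\ga_0}}^m$ with indentation degree $0$ and shift $\boldsymbol1$.

The integers $m$ for which $L_m$ exists form a group, on which $m\mapsto L_m$ is multiplicative. By Lemma~\ref{L:half}, this group contains $2$, and $L_2=-1$ on $N$. Put $L=L_1|_N$ if $L_1$ exists, and $L=\sqrt{-1}$ otherwise. Then $L^2=-1$, and our block is obtained from the block of the Gram matrix by substituting $L$ for $x$. By \S\ref{S:GO}(4), the latter block is invertible over $\Z[x^{\pm1},(x^2-1)^{-1}]$. Since $L^2-1=-2$ is invertible, so is our block. This proves that \eqref{E:gys} is injective.

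The image of \eqref{E:gys} is a subspace of $\cA_p(\pi)$ of dimension $2\binom g{g/2-1}$ on which $\Theta=-1$. As $\alpha\neq\beta$, the Goren--Oort cycles of codimension $g/2$ span a subspace of $\cA_p(\pi)$ of dimension $\binom g{g/2}$ \cite[Theorem~1.1]{TX}. On this subspace $\Theta=1$. The sum of the two subspaces is therefore direct. \qed

\section{Restriction of theta classes}\label{S:theta}

We prove Theorem~\ref{T:key}, keeping the notation of \S\ref{S:quat}. We write $B^1$ for the group of elements of $B$ of reduced norm one, and $E^1$ for the norm-one torus of $E/F$.

\subsection{An embedding}\label{S:embed}
The field $E$ embeds in $B$, since $B$ is ramified only at real places. By weak approximation, we may assume that $\cO_E\otimes\Z_p$ lies in the maximal order $M_2(\cO_F\otimes\Z_p)$. Write $B=E\oplus Ej$ orthogonally for the reduced norm, and let $\mathrm{pr}:B\to E$ be the projection. Let $W$ be the left $E$-vector space $B$ with the hermitian form
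\[
\langle x,y\rangle=a\,\mathrm{pr}(x\bar y).
\]
Here $a\in F^\times$ is a unit above $p$ and is positive at the real places other than $\tau_1,\tau_2$. Then $W$ has signature $(1,1)$ at $\tau_1,\tau_2$ and is positive definite at the other real places. The maximal order at $p$ is a self-dual lattice. The action $x\mapsto xb^{-1}$ identifies $B^1$ with $\SU(W)$, and $\SL_2(\cO_F\otimes\Z_p)$ with the stabilizer of this lattice.

At $\tau=\tau_i$, the decomposition $E\oplus Ej$ is a decomposition $W_\tau^+\oplus W_\tau^-$. It defines a point of $\gH$ with tangent space $\Hom(W_\tau^-,W_\tau^+)$. The complex structure of $\gH$ on this space is given by one of the two embeddings of $E$ above $\tau$. Changing the sign of $a$ at $\tau$ replaces this embedding by its conjugate. We choose the signs so that it is $\psi_\tau$.

Let $W'=E^5$ with the standard form, and put $V=W\oplus W'$. Choose $\psi_\tau$ arbitrarily at the remaining real places. We are then in the situation of \S\ref{S:unitary}, with $n=7$, $D=\{\tau_1,\tau_2\}$ and the given set $\Psi$. The inclusion $\cD_W=\gH^2\to\cD_V$ is holomorphic.

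\begin{lemma}\label{L:morphism}
Given $K_V$, for all sufficiently small $K^p$ the inclusion $\cD_W\to\cD_V$ is induced by a morphism $\mathcal S^\circ\to\mathcal Y$ over $\Z_p^\ur$, where $\mathcal S^\circ$ is the neutral connected component of $\mathcal S$.
\end{lemma}

\begin{proof}
Let $G_1\subset G$ be the subgroup of elements that preserve $W$ and act on $W'$ by a scalar in $E$. The homomorphism $h$ factors through $G_1$, and $\Lambda$ defines a hyperspecial subgroup of $G_1(\Q_p)$. By the extension property, the map of Shimura varieties from $G_1$ to $G$ extends to the towers of integral canonical models.

The data for $G_1$ and $B^\times$ have the same derived group $\Res_{F/\Q}B^1$, the same hyperspecial subgroup of it, and the same domain $\gH^2$. The neutral component over $\Z_p^\ur$ of the prime-to-$p$ tower depends only on these; see \cite[\S3.4]{Kis}, \cite[Corollary~2.17]{TX1} and \cite[Proposition~2.7]{TX}. We obtain a morphism from the limit of the $\mathcal S^\circ$ to $\mathcal Y$. It factors through a finite level.
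\end{proof}

\subsection{Weil representations}\label{S:weil}
Fix the standard additive character of $\A_F/F$. Fix $\delta\in E^\times$ with $\bar\delta=-\delta$ which is a unit above $p$. Fix a unitary Hecke character $\kappa$ of $E$, unramified above $p$, whose restriction to $\A_F^\times$ is the quadratic character of $E/F$.

For $M\in\{W,W',V\}$, the form $\tr_{E/F}(\delta\langle\,,\rangle)$ makes $M$ a symplectic space over $F$. Kudla's splitting attached to $\kappa$ \cite{Kud,HKS} gives a Weil representation $\omega_M$ of $\U(M)(\A_F)$. It carries a theta functional $\vartheta_M$, invariant under $\U(M)(F)$. On $\U(W)\times\U(W')$ we have
\begin{equation}\label{E:product}
\omega_V=\omega_W\boxtimes\omega_{W'},\qquad\vartheta_V=\vartheta_W\otimes\vartheta_{W'} .
\end{equation}
At $p$ all the data are unramified. The self-dual lattice, viewed in the Heisenberg group, fixes a unique line in $\omega_{M,p}$. This line is fixed by the stabilizer of the lattice in $\U(M)$, and it is compatible with \eqref{E:product}. We call a vector $\varphi_f$ in the finite part of $\omega_M$ \emph{spherical} if it is the tensor product of a vector of this line with a vector away from $p$.

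At a real place $\tau$ we use the Fock model. It is a polynomial ring with one variable for each line in an orthogonal decomposition of $M_\tau$. The unitary group of a line with variable $x$ acts on $x^m$ with infinitesimal weight $(m+\frac12)\phi+\frac12\kappa_\tau$. Here $\phi$ is one of the two embeddings above $\tau$, viewed as a character of $E^1(F_\tau)$. It is replaced by its conjugate when the sign of the line, or of $\delta$ at $\tau$, is changed. We choose the signs of $\delta$ so that $\phi=\phi_\tau$ for positive lines, at every $\tau$. If $M_\tau$ is definite, the constant polynomial $1$ is fixed by $\SU(M_\tau)$.

We let $t\in E^1(\A_F)$ act on $\omega_W$ by $\kappa(t)^{-1}\omega_W(t)$, viewing $t$ in the center of $\U(W)$. At a finite place $v$, the plane $W_v$ is split. There the resulting representation of $E^1(F_v)\times\SL_2(F_v)$ is the usual one on the Schwartz space of $E_v$, with $E^1(F_v)$ acting by translations.

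\subsection{Closed forms}\label{S:forms}
Let $M\in\{W,V\}$ and $\tau\in\{\tau_1,\tau_2\}$. The Fock model is $\C[x_1,\dots,x_m,y]$, where $m=\dim M-1$ and $y$ belongs to the negative line. For $M=V$ we let $x_1$ belong to $W_\tau^+$.

The complexified tangent space of the symmetric space of $\SU(M_\tau)$ is $\mathfrak n'\oplus\mathfrak n''$, where the center of $\U(M^+_\tau)$ acts on $\mathfrak n'$ by $\phi_\tau$ and on $\mathfrak n''$ by $\bar\phi_\tau$. A basis $e_1,\dots,e_m$ of $\mathfrak n'$ acts by multiplication by $x_1y,\dots,x_my$. The space $\mathfrak n''$ acts by combinations of the operators $\partial_{x_i}\partial_y$. Define
\[
c_\tau:\mathfrak n'\oplus\mathfrak n''\to\C[x_1,\dots,x_m,y],\qquad c_\tau(e_i)=x_i,\quad c_\tau(\mathfrak n'')=0 .
\]

The maximal compact subgroup of $\SU(M_\tau)$ consists of the pairs $(A,t)\in\U(M_\tau^+)\times\U(M_\tau^-)$ with $t\det A=1$. It acts on the polynomial $1$ by $\phi_\tau(\det A)^{1/2}\bar\phi_\tau(t)^{1/2}=\bar\phi_\tau(t)$. This is also the character by which it acts on the operator of multiplication by $y$. Hence $x_i$ transforms in the same way as $e_i$, and $c_\tau$ is equivariant. Moreover
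\[
(x_iy)x_j-(x_jy)x_i=0,\qquad\partial_{x_i}\partial_y\,x_j=0 ,
\]
so $c_\tau$ is a cocycle in relative Lie algebra cohomology. The holomorphic tangent space is $\mathfrak n'$ exactly when $\psi_\tau=\phi_\tau$. So $c_\tau$ has type $(1,0)$ in that case, and type $(0,1)$ otherwise.

For a vector $\varphi_f$ in the finite part of $\omega_M$, the function
\[
\gamma\longmapsto\vartheta_M\big(\omega_M(\gamma)(c_{\tau_1}\otimes c_{\tau_2}\otimes1\otimes\varphi_f)\big),\qquad \gamma\in\SU(M)(F\otimes\R),
\]
therefore defines a closed $2$-form $\eta_M(\varphi_f)$ on $\cD_M$. It is invariant under the elements of $\SU(M)(F)$ that fix $\varphi_f$. The tangent space of $\cD_W$ involves only $e_1$, and $c_\tau(e_1)=x_1$ is constant in the variables of $W'$. So \eqref{E:product} gives
\begin{equation}\label{E:restrict}
\eta_V(\varphi_f\otimes\varphi_f')|_{\cD_W}=\vartheta_{W'}(1\otimes\varphi'_f)\cdot\eta_W(\varphi_f).
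\end{equation}
The form $\eta_W(\varphi_f)$ has the type of $H^\Psi$. It corresponds to the automorphic form
\[
f_{\varphi_f}(\gamma)=\vartheta_W\big(\omega_W(\gamma)(\varphi_\infty\otimes\varphi_f)\big)\quad\text{on }B^1(\A_F),
\]
where $\varphi_\infty$ is $x_1$ at $\tau_1,\tau_2$ and $1$ at the other real places. As $\mathfrak n''$ kills $x_1$, this form has weight $2$ and is holomorphic or antiholomorphic in each variable. So $\eta_W(\varphi_f)$ is harmonic.

\begin{lemma}\label{L:const}
There is a spherical $\varphi'_f$ with $\vartheta_{W'}(1\otimes\varphi'_f)\neq0$.
\end{lemma}

\begin{proof}
Start with any nonzero spherical $\varphi'_f$. The function $z\mapsto\vartheta_{W'}(z(1\otimes\varphi_f'))$ on the adelic Heisenberg group is nonzero, by Parseval's formula. It is continuous and left invariant under the rational points. By weak approximation, $W'+W'\otimes\A^{\infty,p}$ is dense in $W'\otimes\A$. So the function is nonzero at some $z$ whose components at $p$ and $\infty$ are trivial. Replace $\varphi'_f$ by $z\varphi_f'$.
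\end{proof}

\begin{lemma}\label{L:lift}
There is a spherical $\varphi_f$ such that $f_{\varphi_f}$ is a nonzero cusp form on $B^1(\A_F)$ with the following property. For almost all $v$, it is an eigenvector of the spherical Hecke algebra of $\SL_2(F_v)$, with the same eigenvalues as the spherical vector of $\pi_v$.
\end{lemma}

\begin{proof}
Let $\xi$ be the restriction of $\chi$ to $E^1(\A_F)$, so that $\xi_\tau=\phi_\tau$. The vector $\varphi_\infty$ transforms under $E^1(F\otimes\R)$ by $\xi_\infty$. Indeed, its weight is $\frac32\phi_\tau+\frac12\bar\phi_\tau$ at $\tau_1,\tau_2$ and $\frac12\phi_\tau+\frac12\phi_\tau$ elsewhere. Consider the theta lift
\[
\theta_\xi(\varphi)(\gamma)=\int_{E^1(F)\backslash E^1(\A_F)}\vartheta_W\big(\omega_W(\gamma)\,t\varphi\big)\,\xi(t)^{-1}dt,\qquad \gamma\in\U(W)(\A_F).
\]
It is cuspidal, because $\xi\neq1$.

We apply the Rallis inner product formula \cite[Theorem~1.3]{GQT} to the lift from a line to a plane. Let $\varphi=\otimes\varphi_v$, and let $S$ be a finite set of places, containing the real ones, outside of which all the data and the vectors are unramified. The formula reads
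\[
\|\theta_\xi(\varphi)\|^2=C_S\,L^S(1,\xi_E)\prod_{v\in S}\int_{E^1(F_v)}\langle t\varphi_v,\varphi_v\rangle\,\xi_v(t)^{-1}dt ,
\]
where $C_S\neq0$ and $\xi_E(z)=\xi(z/\bar z)$. We may take $S$ prime to $p$. The character $\xi_E$ is unitary and nontrivial at infinity, so $L^S(1,\xi_E)$ is finite and nonzero. The archimedean integrals are nonzero for $\varphi_\infty$. At a finite place $v\in S$, take for $\varphi_v$ the characteristic function of a small compact open subgroup of $E_v^\times$; the integral is then positive. Hence $\theta_\xi(\varphi_\infty\otimes\varphi_f)\neq0$ for some spherical $\varphi_f$.

Let $T_\infty$ be the compact torus of $\U(W)(F\otimes\R)$ preserving $E\oplus Ej$, and let $U_p$ be the stabilizer of the self-dual lattice at $p$. Both act on $\varphi_\infty\otimes\varphi_f$ by characters. Taking determinants and using weak approximation for $E^1$, we get
\[
\U(W)(\A_F)=\U(W)(F)\cdot B^1(\A_F)\cdot T_\infty U_p\U(W)(\A_F^{\infty,p}).
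\]
After translating $\varphi_f$ by an element of $\U(W)(\A_F^{\infty,p})$, we may therefore assume that $\theta_\xi(\varphi_\infty\otimes\varphi_f)$ is nonzero on $B^1(\A_F)$. Again by weak approximation, the integral defining $\theta_\xi$ is a finite sum over elements of $E^1(\A_F^{\infty,p})$. So the restriction of $\theta_\xi(\varphi_\infty\otimes\varphi_f)$ to $B^1(\A_F)$ is of the form $f_{\varphi_f''}$, with $\varphi''_f$ spherical.

Finally, at a finite place $v$, the map $\theta_\xi$ factors through the $\xi_v$-coinvariants of the Schwartz space of $E_v$. By the construction of $\pi_v$ from the Weil representation \cite[\S\S1, 3, 4]{JL}, these coinvariants embed in $\pi_v$ as a representation of $\SL_2(F_v)$. This gives the assertion about Hecke eigenvalues.
\end{proof}

\subsection{Proof of Theorem~\ref{T:key}}
Choose $\varphi'_f$ and $\varphi_f$ as in Lemmas~\ref{L:const} and~\ref{L:lift}. Take $K_V^p$ neat and so small that $K_V\cap\SU(V)(\A_F^\infty)$ fixes $\varphi_f\otimes\varphi'_f$. The neutral component of $\mathcal Y(\C)$ is $\Gamma_V\backslash\cD_V$, where $\Gamma_V=G(\Q)_+\cap K_V$. An element of $\Gamma_V$ has multiplier $1$. Its determinant is a unit of norm one in $E$, hence a root of unity, hence $1$ by neatness. So $\Gamma_V\subset\SU(V)(F)$, and $\eta_V(\varphi_f\otimes\varphi'_f)$ defines a class in $H^2(\mathcal Y(\C))=H^2(Y)$.

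Since $\Psi$ is balanced, this class is algebraic on $Y$ by Theorem~\ref{T:unitary}. Pull it back by the morphism of Lemma~\ref{L:morphism}, shrinking $K^p$ as needed. By \eqref{E:restrict}, the class of $\eta_W(\varphi_f)$ is algebraic on $\mathcal S^\circ_k$. Extend it by zero to a class $c\in H^2(\mathcal S_k)$. This class is algebraic and cuspidal, and it has the type of $H^\Psi$. It is nonzero, because $f_{\varphi_f}\neq0$ and $B^1$ satisfies strong approximation.

Write $c=\sum c_{\pi'}$ according to the cuspidal representations $\pi'$ of weight $2$ and level $K$. The projectors are given by prime-to-$p$ Hecke operators. So each $c_{\pi'}$ is algebraic and has the same type as $c$.

Restrict the corresponding automorphic forms to $B^1(\A_F)$. For almost all $v$, the restriction of the $\pi'$-term is an eigenvector for $\SL_2(F_v)$ with the eigenvalues of $\pi'_v$. The sum of these restrictions is $f_{\varphi_f}$. By Lemma~\ref{L:lift}, there is therefore a $\pi'$ with $c_{\pi'}\neq0$ such that $\pi'_v$ and $\pi_v$ have the same adjoint parameter for almost all $v$. By \cite[Theorem~4.1.2]{Ram}, we have $\pi=\pi'\otimes\nu$ for a Hecke character $\nu$. It has finite order, since both central characters do. It is unramified above $p$, since $\pi$ and $\pi'$ are spherical there.

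After shrinking $K^p$ again, $\nu\circ\Nrd$ is a locally constant function on $\mathcal S(\C)$, and hence on $\mathcal S_k$. Multiplication by it preserves types and algebraicity. It takes $c_{\pi'}$ to a nonzero algebraic class in $\pi^{K}\otimes H^\Psi$, where $\pi^K$ denotes the $K$-fixed vectors of the finite part of $\pi$. The algebraic classes are stable under the prime-to-$p$ Hecke algebra, which acts irreducibly on $\pi^K$. So all of $\pi^K\otimes H^\Psi$ is algebraic. Pushing forward gives the same conclusion at the original level. \qed

\appendix

\section{Deligne--Lusztig varieties of small dimension}

We say that a smooth $k$-variety $T$ \emph{has property} (D) if every class in $H^2_\pure(T)$ vanishes on some dense open subset of $T$.

\begin{prop}\label{P:app}
Let $H$ be a connected reductive group over $\FF_q$ all of whose simple factors are of type $A$. If $u$ is an element of its Weyl group with $\ell(u)\leq3$, then the Deligne--Lusztig variety $X(u)$ has property \textup{(D)}.
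\end{prop}

\begin{proof}
If $T'\subset T$ is a dense open subset, then $H^2_\pure(T)\to H^2_\pure(T')$ is surjective. So (D) is a birational property. It depends only on the perfection of $T$. It passes from $T$ to $T\times\mathbb G_m$, since both have the same $H^2_\pure$.

Write $\sigma$ for the Frobenius of $H$. Let $s$ be a simple reflection and $u'=su\sigma(s)$. The proof of \cite[Theorem~1.6]{DL} gives two facts. If $\ell(u')=\ell(u)$, then $X(u)$ and $X(u')$ have isomorphic perfections. If $\ell(u')=\ell(u)-2$, then a dense open subset of $X(u)$ is, after perfection, a $\mathbb G_m$-bundle over $X(su)$. By \cite[Theorem~2.6]{GKP}, any $u$ can be brought to an element of minimal length in its $\sigma$-conjugacy class by such moves. By induction on the length, we may assume that $u$ has minimal length in its class.

The variety $X(u)$ is a disjoint union of copies of the corresponding variety for the Levi subgroup generated by the $\sigma$-orbits in the support of $u$. So we may assume that this support meets every orbit. The class of $u$ is then elliptic \cite[\S7]{He}. Now $X(u)$ is a product over the $\FF_q$-simple factors of the adjoint group. In each of them, length-preserving moves bring $u$ into a single absolutely simple factor. Thus $X(u)$ is, up to perfection, a product of varieties $T_i$. Each $T_i$ is attached to an elliptic element $u_i$ of length at most $3$ in a group of type $A_m$ or ${}^2A_m$ over some field $\FF_{q'}$.

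Let $\rho$ be the number of Frobenius orbits of simple reflections in that group. The elliptic elements are the $(m+1)$-cycles in type $A_m$. In type ${}^2A_m$ they are the elements $u$ such that all cycles of $uw_0$ are odd, where $w_0$ is the longest element. In both cases they all have the same sign. Hence $\ell(u_i)\equiv\rho\pmod 2$ and $\rho\leq\ell(u_i)\leq3$. There are two possibilities.
\begin{enumerate}
\item $\rho=1$ and $\ell(u_i)=3$. Then the type is ${}^2A_2$ and $u_i=w_0$. So $T_i$ is open in the flag variety. It has property (D), and $H^1_\pure(T_i)=0$.
\item $\ell(u_i)=\rho$, so that $u_i$ is a Coxeter element. By Lusztig's table \cite[(7.3)]{Lus}, the eigenvalues on $H_c^*(T_i)$ of the Frobenius (of its square, in type ${}^2A_m$) are powers of $q'$ up to sign. On $H_c^{2\rho-2}(T_i)$ the only possible eigenvalues are $q'^{\,\rho-2}$ in type $A_m$, and $q'^{\,2\rho-4}$ and $-q'^{\,2\rho-3}$ in type ${}^2A_m$. These have weight less than $2\rho-2$. By duality, $H^2_\pure(T_i)=0$.
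\end{enumerate}

By the K\"unneth formula, it remains to consider the terms $H^1_\pure(T_i)\otimes H^1_\pure(T_j)$ with $i\neq j$. Each $T_i$ has a smooth projective compactification $\overline T_i$ \cite[\S9]{DL}, and $H^1(\overline T_i)=H^1_\pure(T_i)$. By the description of the eigenvalues above, the Albanese variety of $\overline T_i$ is supersingular. Tate's theorem \cite{Tate} shows that $H^1(\overline T_i)\otimes H^1(\overline T_j)$ is spanned by divisor classes. These vanish on a dense open subset.
\end{proof}

\end{document}
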